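\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\BMO}{{\rm BMO}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\newtheorem{thmb}{Theorem}
\renewcommand{\thethmb}{\arabic{thmb}b}
\newtheorem{thms}{Theorem}
\renewcommand{\thethms}{\arabic{thms}s}
\newtheorem{lemb}{Lemma}
\renewcommand{\thelemb}{\arabic{lemb}b}
\newtheorem{lems}{Lemma}
\renewcommand{\thelems}{\arabic{lems}s}
\newtheorem{prop}{Proposition}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}

\begin{document}

\title[The John--Nirenberg inequality for general measures]{Dimension-free John--Nirenberg inequalities for log-concave and general measures}
\author{Claude}
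\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the John--Nirenberg inequality with absolute constants for every log-concave probability measure on $\R^n$, in particular on every convex body, with $\BMO$ defined by Euclidean balls. This follows from an inequality that requires nothing of the measure except that it vanish on spheres; there, the balls are allowed to carry positive affine weights. Induction on scales is replaced by a monotonicity formula for a Bellman function with values in the Lorentz cone. For simplices with affine weights, we show that the sharp one-dimensional inequality of Slavin and Vasyunin holds unchanged for every measure in every dimension, and that it remains sharp for Lebesgue measure.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

A function of bounded mean oscillation is exponentially integrable \cite{jn}. This paper is concerned with how that fact depends on the dimension and on the underlying measure.

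Write $\av{\varphi}{J}$ for the average of $\varphi$ over $J$. On the line, the best constants are known.

\begin{theorem*}[Slavin, Vasyunin \cite{sv}]
If $\av{\varphi^2}{J}-\av{\varphi}{J}^2\le\ve^2<1$ for all subintervals $J$ of an interval $I$, then
\begin{equation}\label{sv}
\av{e^\varphi}{I}\le\frac{e^{-\ve}}{1-\ve}\,e^{\av{\varphi}{I}}.
\end{equation}
Neither the constant nor the range $\ve<1$ can be improved.
\end{theorem*}

The proof combines a locally concave Bellman function with a lemma that cuts an interval in two at a well-chosen point. The paper \cite{sv} asks what could replace that lemma in $\R^n$, and conjectures that \eqref{sv} holds for cubes in all dimensions.

Let us recall what has been learned since. The dyadic constant degenerates as the dimension grows \cite{sv2}. The one-dimensional estimates survive if one uses all rectangles \cite{kor}, which changes the space, or if one averages against the heat or Poisson kernel \cite{sz}. For Lebesgue measure and balls, \cite{sz} gives a decay rate of order $n^{-1/2}$. For cubes, that rate is due to Wik \cite{wik}. Cwikel, Sagher, and Shvartsman \cite{css} reduced the dimension-free inequality to a question about partitions of a cube into three sets, and their question has recently been answered.

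\begin{theorem*}[Xie \cite{xie}]
There is an absolute constant $c>0$ such that, for every cube $Q\subset\R^n$ and every $\varphi$ whose mean oscillation on each parallel subcube is at most $1$,
$$
|\{x\in Q\colon|\varphi-\av{\varphi}{Q}|>t\}|\le2e^{-ct}|Q|.
$$
\end{theorem*}

The proof uses the product structure of Lebesgue measure on the cube. The best value of $c$ reported in \cite{xie} is about $10^{-7}$. For non-doubling measures, Mateu, Mattila, Nicolau, and Orobitg \cite{mmno} proved the inequality for cubes, with constants depending on $n$, and showed that its usual local form can fail for balls.

We have two aims. The first is a dimension-free theory that needs no product structure, translation invariance, or doubling. We prove the John--Nirenberg inequality for balls, with the rate $1/680$, for \emph{all log-concave probability measures}. If the balls may carry positive affine weights, the rate is $1/85$ for \emph{all probability measures that vanish on spheres}. For Lebesgue measure such weights change the $\BMO$ norm by a factor of at most $4$.

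The second aim is an exact result. With affinely weighted simplices in place of intervals, \eqref{sv} holds with the same constant for every measure and every $n$. For Lebesgue measure this is a sharp inequality, in an equivalent norm, on the classical space $\BMO$. The conjecture of \cite{sv} thus becomes true when cubes are replaced by weighted simplices. We make no claim about cubes themselves.

The main novelty is the method used for balls. We do not split or cover anything. Instead, we regard the mass and the first moments of a measure in a ball as a divergence-free vector field on the space of all balls, with values in the Lorentz cone. Applying the functional calculus of that cone to a pair of such fields gives a new field, whose divergence can be computed exactly. The formula yields an inequality in which neither the measure nor the dimension appears.

\section{The Bellman setup}

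Let $\mu$ be a Radon measure on $\R^n$. If $0<\mu(A)<\infty$, then $\mu_A$ is the restriction of $\mu$ to $A$, normalized to have mass $1$. We write $\av{\varphi}{\nu}=\int\varphi\,d\nu$ and $\av{\varphi}{A}=\av{\varphi}{\mu_A}$. We call $\mu$ \emph{log-concave} if it has a log-concave density. Balls and simplices are open, and those of measure zero are omitted from all suprema.

A \emph{tilt} of a ball or simplex $A$ is a probability measure
$$
\nu=\frac{\ell}{\av{\ell}{A}}\,\mu_A,\qquad \ell\text{ affine and positive on }A.
$$
The tilts of $A$ form a convex set containing $\mu_A$. For balls we use the norms
$$
\|\varphi\|_{b}=\sup_{B}\av{|\varphi-\av{\varphi}{B}|}{B},\qquad
\|\varphi\|_{tb}=\sup_{B}\ \sup_{\nu\text{ tilt of }B}\av{|\varphi-\av{\varphi}{\nu}|}{\nu},
$$
where $B$ runs over all Euclidean balls in $\R^n$. For simplices we fix a simplex $S_0$, let $S$ run over its positive homothetic copies contained in $S_0$, and put
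$$
\|\varphi\|_{s}=\sup_{S}\av{|\varphi-\av{\varphi}{S}|}{S},\qquad
\|\varphi\|_{ts}=\sup_{S}\ \sup_{\nu\text{ tilt of }S}\bigl(\av{\varphi^2}{\nu}-\av{\varphi}{\nu}^2\bigr)^{1/2}.
$$

\subsection{The variables for simplices}
These are $x=(\av{\varphi}{\nu},\av{\varphi^2}{\nu})$. If $\|\varphi\|_{ts}\le\ve$, they lie in $\Omega_\ve=\{x\in\R^2\colon x_1^2\le x_2\le x_1^2+\ve^2\}$. For $0<\ve<1$, the Bellman function found in \cite{sv} is
$$
\mathbf B_\ve(x)=\frac{1-r}{1-\ve}\,e^{x_1+r-\ve},\qquad r=\sqrt{\ve^2+x_1^2-x_2}.
$$
It is shown there that $\mathbf B_\ve$ is concave on every segment contained in $\Omega_\ve$. Since $(1-r)e^r$ decreases for $r\ge0$,
\begin{equation}\label{Bbounds}
e^{x_1}\le\mathbf B_\ve(x)\le\frac{e^{-\ve}}{1-\ve}\,e^{x_1},\qquad x\in\Omega_\ve .
\end{equation}

\subsection{The variables for balls}
Write vectors of $\R^{1+n}$ as $a=(a_0,a')$, and let $e_0,\dots,e_n$ be the standard basis. Put
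$$
[a,b]=a_0b_0-a'\cdot b',\qquad \CC=\{a\colon a_0\ge|a'|\}.
$$
Then $[a,b]\ge0$ for $a,b\in\CC$. We identify the ball $B=B(y,R)$ with the point $(R,y)$ of $\HH=(0,\infty)\times\R^n$. For a vector field $X$ on $\HH$, set $\dv X=\partial_RX_0+\dv_yX'$. Given a Borel function $f$ with $0\le f\le1$, let
\begin{equation}\label{PQ}
P=\frac1{|B|}\int_B\Bigl(1,\frac{y-x}R\Bigr)d\mu(x),\qquad
Q=\frac1{|B|}\int_B\Bigl(1,\frac{y-x}R\Bigr)f(x)\,d\mu(x).
\end{equation}
If $\mu$ vanishes on spheres, these fields are continuous. We have $P=0$ when $\mu(B)=0$; otherwise $P$ is in the interior of $\CC$. By Fubini's theorem, $\int Q_0(R,y)\,dy=\int f\,d\mu$ for each $R$.

The affine functions positive on $B$ are precisely $x\mapsto[a,(1,\frac{y-x}R)]$ with $a\in\CC\setminus\{0\}$. For the corresponding tilt,
\begin{equation}\label{tilt}
\av{f}{\nu}=[a,Q]/[a,P].
\end{equation}

Let $p$ be in the interior of $\CC$ and $q\in\R^{1+n}$. Denote by $t_-\le t_+$ the minimum and the maximum of $[a,q]/[a,p]$ over $a\in\CC\setminus\{0\}$. After a Lorentz transformation we may assume $p=(c,0)$, and then $t_\pm=(q_0\pm|q'|)/c$. From this we read off that
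\begin{equation}\label{N}
N(\tau):=\frac{[q-\tau p,q-\tau p]}{[p,p]}=(\tau-t_+)(\tau-t_-).
\end{equation}
We also see that if $t_-=t_+=t$, then $q=tp$, while if $t_-<t_+$, the equations
$$
p=p_++p_-,\qquad q=t_+p_++t_-p_-
$$
define two vectors $p_\pm\in\partial\CC$ with $[p_+,p_-]=\frac12[p,p]$. (In the special frame, $p_\pm=\frac c2(1,\pm q'/|q'|)$.) For a continuous function $\psi$, our vector-valued Bellman function is
\begin{equation}\label{J}
J_\psi(p,q)=\psi(t_+)\,p_++\psi(t_-)\,p_- .
\end{equation}
We set $J_\psi(p,tp)=\psi(t)p$ and $J_\psi(0,0)=0$. This is the usual spectral calculus of the Lorentz cone with unit $p$; see \cite{fk}.

The map $\psi\mapsto J_\psi$ is linear, $J_1=p$, $J_\tau=q$, and $J_\psi\in\CC$ whenever $\psi(t_\pm)\ge0$. Since $|p_+|+|p_-|=\sqrt2\,p_0$, we have $|J_\psi|\le\sqrt2\,p_0\max|\psi(t_\pm)|$, and $J_\psi$ is continuous, also across $t_-=t_+$. For the fields \eqref{PQ}, formula \eqref{tilt} shows that $t_\pm\in[0,1]$ are the extreme tilted averages of $f$ over $B$.

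\section{Main results}

Statements about balls carry the letter ``b'' and statements about simplices the letter ``s.''

\begin{thmb}\label{t1b}
Let $\mu$ be a log-concave probability measure on $\R^n$. If $\varphi\in L^1(\mu)$ and $\|\varphi\|_b\le1$, then
$$
\mu\{|\varphi-\av{\varphi}{\mu}|>t\}\le2e^{-t/680},\qquad t\ge0 .
$$
\end{thmb}

In particular, $\mu$ may be the uniform measure on an arbitrary convex body $K$. The oscillation is then measured on the sets $B\cap K$.

\begin{thmb}\label{t2b}
Let $\mu$ be any probability measure on $\R^n$ that vanishes on spheres. If $\varphi\in L^1(\mu)$ and $\|\varphi\|_{tb}\le1$, then
$$
\mu\{|\varphi-\av{\varphi}{\mu}|>t\}\le2e^{-t/85},\qquad t\ge0 .
$$
\end{thmb}

Both results come from a statement about three sets, of the kind proposed for cubes in \cite{css}. Here the measure may be infinite.

\begin{thmb}\label{t3b}
Let $\mu$ be a Radon measure on $\R^n$ that vanishes on spheres, and let $\R^n=E\cup F\cup G$ be a Borel partition with $\mu(E)<\infty$ and
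$$
20\,\mu(G)<\mu(E)\le\mu(F).
$$
Then some ball has a tilt $\nu$ with $\nu(E)\ge\frac14$ and $\nu(F)\ge\frac14$.
\end{thmb}

The first two theorems have the following counterparts for simplices.

\begin{thms}\label{t1s}
There is an absolute constant $C$ such that, for every log-concave probability measure on $S_0$ and every $\varphi\in L^1(\mu)$,
$$
\|\varphi\|_s\le\|\varphi\|_{ts}\le C\|\varphi\|_s .
$$
If $\|\varphi\|_s\le1/(2C)$, then $\av{\exp|\varphi-\av{\varphi}{S_0}|}{S_0}\le3$.
\end{thms}

\begin{thms}\label{t2s}
Let $\mu$ be any probability measure on $S_0$, and let $0<\ve<1$. If $\varphi\in L^2(\mu)$ and $\|\varphi\|_{ts}\le\ve$, then
\begin{equation}\label{sharp}
\av{e^\varphi}{S_0}\le\mathbf B_\ve\bigl(\av{\varphi}{S_0},\av{\varphi^2}{S_0}\bigr)\le\frac{e^{-\ve}}{1-\ve}\,e^{\av{\varphi}{S_0}} .
\end{equation}
For normalized Lebesgue measure, in every dimension, the constant $e^{-\ve}/(1-\ve)$ is sharp, and no finite constant exists for $\ve\ge1$.
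\end{thms}

Log-concavity enters only through the following classical fact.

\begin{prop}\label{pr1}
Let $\mu$ be log-concave and let $\ell$ be affine and positive on a ball or simplex $A$. Then $\av{\ell^2}{A}\le2\av{\ell}{A}^2$. Consequently, every tilt $\nu$ of $A$ satisfies $\av{|g|}{\nu}^2\le2\av{g^2}{A}$ for all $g$.
\end{prop}

\begin{proof}
By Pr\'ekopa's theorem \cite{pr}, $\mu((1-s)A_0+sA_1)\ge\mu(A_0)^{1-s}\mu(A_1)^s$ for convex sets $A_0,A_1$ and $0<s<1$. Hence $T(t)=\mu_A\{\ell>t\}$ is log-concave. As $T(0)=1$, we get $T(s+t)\le T(s)T(t)$ for $s,t\ge0$. Integration in $s$ and $t$ gives the first claim. The second follows by the Cauchy--Schwarz inequality.
\end{proof}

Let us deduce Theorems~\ref{t1b} and~\ref{t2b} from Theorem~\ref{t3b}, following \cite{css}. By Proposition~\ref{pr1}, for log-concave $\mu$ the conclusion of Theorem~\ref{t3b} implies $\mu_B(E),\mu_B(F)\ge\frac1{32}$. Put $h=32$ for Theorem~\ref{t1b} and $h=4$ for Theorem~\ref{t2b}. Let $m$ be a median of $\varphi$. For $\lambda\ge m$, take
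$$
E=\{\varphi>\lambda+h\},\qquad F=\{\varphi\le\lambda\},\qquad G=\{\lambda<\varphi\le\lambda+h\}.
$$
Then $\mu(E)\le\frac12\le\mu(F)$. If $\mu(E)>20\mu(G)$, one of the measures $\nu$ in the definition of the norm gives both $E$ and $F$ mass at least $1/h$. Then $\av{|\varphi-c|}{\nu}>1$ for every constant $c$, which is impossible. Therefore
$$
\mu\{\varphi>\lambda+h\}\le\tfrac{20}{21}\,\mu\{\varphi>\lambda\}.
$$
We iterate this and do the same for $-\varphi$, obtaining $\mu\{|\varphi-m|>t\}\le(\frac{20}{21})^{t/h-1}$ for all real $t$. Exhausting $\R^n$ by balls, we also get
$$
|\av{\varphi}{\mu}-m|\le\av{|\varphi-m|}{\mu}\le\av{|\varphi-\av{\varphi}{\mu}|}{\mu}\le1 .
$$
Thus $\mu\{|\varphi-\av{\varphi}{\mu}|>t\}\le2\,(\frac{20}{21})^{t/h}$. Since $\log\frac{21}{20}>\frac4{85}$, both theorems follow.

\section{The case of balls}

Theorem~\ref{t3b} rests on the following monotonicity property.

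\begin{lemb}\label{l1b}
Let $\mu$ be a Radon measure vanishing on spheres, and let $P,Q$ be given by \eqref{PQ}. Then the distribution
$$
\Lambda=-\dv J_{\tau^2}(P,Q)
$$
is a nonnegative measure on $\HH$. If $\psi\in C^2[0,1]$ and $\psi''$ is Lipschitz, then $\dv J_\psi(P,Q)$ is a measure as well, and
\begin{equation}\label{dom}
|\dv J_\psi(P,Q)|\le\bigl(\tfrac12\|\psi''\|_\infty+\tfrac16\|\psi'''\|_\infty\bigr)\Lambda .
\end{equation}
\end{lemb}

We postpone its proof and show first how it is used.

\begin{proof}[Proof of Theorem~\ref{t3b}]
The measure $\mu$ has no atoms. Moving a small part of $E$ into $G$ if necessary, we may assume $\mu(E)<\mu(F)$. Suppose that no tilt of any ball gives both $E$ and $F$ mass at least $\frac14$. We will show that $\mu(E)\le20\mu(G)$.

Take $f=1_G$ and $\psi(\tau)=(1-2\tau)_+^3$, and put
$$
U=J_\psi(P,Q),\qquad W=J_{\tau^2}(P,Q).
$$
Since $\|\psi''\|_\infty=24$ and $\|\psi'''\|_\infty=48$, Lemma~\ref{l1b} gives $|\dv U|\le20\Lambda$. On $[0,1]$ we have $\max(0,1-6\tau)\le\psi\le1$ and $0\le\tau^2\le\tau$. Hence
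\begin{equation}\label{UW}
U,W\in\CC,\qquad P_0-6Q_0\le U_0\le P_0,\qquad W_0\le Q_0 .
\end{equation}
Below, $\zeta\in C_c^\infty(0,\infty)$ is a function that increases from $0$ to $1$ on $[r,2r]$, equals $1$ on $[2r,T]$, and decreases to $0$ on $[T,2T]$. Also, $\beta\in C_c^\infty(\R^n)$ satisfies $0\le\beta\le1$ and equals $1$ near the origin.

\smallskip
{\bf Step 1. The total dissipation.}
Let $w(R)=\int W_0(R,y)\,dy$. By \eqref{UW}, $0\le w\le\mu(G)$ and $|W'|\le W_0$. Test $\Lambda$ against $\zeta(R)\beta(y/L)$ and let $L\to\infty$. This gives $\int\zeta\,d\Lambda\le\int\zeta'w\,dR\le\mu(G)$. Letting $r\to0$ and $T\to\infty$, we obtain
\begin{equation}\label{total}
\Lambda(\HH)\le\mu(G).
\end{equation}

\smallskip
{\bf Step 2. The field $U$ splits in two.}
Let $\mathcal O\subset\HH$ be the open set of balls of positive measure. Let $\mathcal A_E$ consist of those balls in $\mathcal O$ that have a tilt with
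$$
\nu(G)\le\tfrac12,\qquad\nu(E)\ge\nu(F).
$$
Define $\mathcal A_F$ in the same way, with $E$ and $F$ interchanged. Both sets are relatively closed in $\mathcal O$. Indeed, the tilts are parametrized by the compact set $\CC\cap\{a_0=1\}$, and by \eqref{tilt} the masses $\nu(E),\nu(F),\nu(G)$ are jointly continuous in $a$ and the ball.

The two sets are disjoint. A ball lying in both would have, by convexity, a tilt with $\nu(G)\le\frac12$ and $\nu(E)=\nu(F)$, which we have excluded.

On $\mathcal O\setminus(\mathcal A_E\cup\mathcal A_F)$ we have $t_->\frac12$, so that $U=0$. Consequently, in a neighborhood of any point of $\mathcal O$, the field
$$
V=1_{\mathcal A_E}U
$$
coincides either with $U$ or with $0$. Hence $V$ is continuous on $\mathcal O$, and there $|\dv V|\le20\Lambda$.

We claim that the one-sided bound
\begin{equation}\label{divV}
\dv V\ge-20\Lambda
\end{equation}
holds on all of $\HH$. The function $H(R,y)=\int(R^2-|x-y|^2)_+\,d\mu(x)$ is of class $C^1$, with $\mathcal O=\{H>0\}$ and $\nabla H=2R|B|\,(P_0,-P')$. Thus $V\cdot\nabla H=2R|B|\,[V,P]\ge0$. Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Then
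$$
\dv\bigl(\chi(kH)V\bigr)=\chi(kH)\dv V+k\chi'(kH)\,V\cdot\nabla H\ge-20\Lambda
$$
on $\HH$. Letting $k\to\infty$ proves \eqref{divV}.

\smallskip
{\bf Step 3. The flux of $V$.}
Let $v(R)=\int V_0(R,y)\,dy$. If $B\in\mathcal A_E$, then $B\notin\mathcal A_F$, so either $\mu_B(G)>\frac12$ or $\mu_B(E)>\mu_B(F)$. In both cases $\mu_B(E\cup G)>\frac12$. By \eqref{UW},
\begin{equation}\label{Vbound}
|V'|\le V_0\le 2\,\frac{\mu((E\cup G)\cap B)}{|B|}.
\end{equation}
In particular $v\le2\mu(E\cup G)<\infty$. Testing \eqref{divV} as in Step~1 and using \eqref{total}, we get $\int\zeta'v\,dR\le20\mu(G)$. Therefore
\begin{equation}\label{flux}
\liminf_{R\to0}v(R)-\limsup_{R\to\infty}v(R)\le20\,\mu(G).
\end{equation}

\smallskip
{\bf Step 4. Large balls.}
Choose $R_0$ with $\mu(F\cap B(0,R_0))>\mu(E)$. Since $\mu(E)>\mu(G)$, every ball containing $B(0,R_0)$ lies in $\mathcal A_F$. So $V(R,y)=0$ for $|y|<R-R_0$. By \eqref{Vbound} and dominated convergence,
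$$
v(R)\le2\int_{E\cup G}\frac{|B(x,R)\setminus B(0,R-R_0)|}{|B(x,R)|}\,d\mu(x)\longrightarrow0,\qquad R\to\infty .
$$

\smallskip
{\bf Step 5. Small balls.}
Let $\gamma=\mu_B(E)$, with $\gamma=0$ outside $\mathcal O$. If $\gamma\ge\frac12$, then $B\in\mathcal A_E$, and \eqref{UW} gives $V_0\ge P_0(1-6(1-\gamma))$. It follows that
$$
V_0\ge P_0\bigl(\gamma-12\gamma(1-\gamma)\bigr).
$$
This also holds when $\gamma<\frac12$, because then the right side is not positive. Integrating in $y$, we obtain
$$
v(R)\ge\mu(E)-12\int P_0\,\gamma(1-\gamma)\,dy .
$$
Now $\gamma(1-\gamma)=\min_c\av{(1_E-c)^2}{B}$. For $g\in C_c(\R^n)$, the choice $c=g(y)$ gives
$$
\int P_0\,\gamma(1-\gamma)\,dy\le\int\frac1{|B(x,R)|}\int_{B(x,R)}\bigl(1_E(x)-g(y)\bigr)^2dy\,d\mu(x).
$$
As $R\to0$, the right side tends to $\int(1_E-g)^2d\mu$, which can be made arbitrarily small. Hence $\liminf_{R\to0}v(R)\ge\mu(E)$.

By \eqref{flux} and Step~4, $\mu(E)\le20\mu(G)$. This contradicts the hypothesis.
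\end{proof}

Lemma~\ref{l1b} follows from an exact formula. Let $\sigma$ be the uniform probability measure on the unit sphere of $\R^n$, and write $Z=(1,\omega)$ for $|\omega|=1$.

\begin{lemb}\label{l2b}
Let $d\mu=\rho\,dx$, where $\rho>0$ and $f$ are smooth, and let $\psi$ be a polynomial. Then $J_\psi(P,Q)$ is smooth. Its divergence vanishes at the points where $t_-=t_+$. At all other points,
\begin{equation}\label{identity}
R\,\dv J_\psi(P,Q)=P_0\,D_\psi\Bigl(\frac{Q_0}{P_0}\Bigr)
+n\int\frac{[Z,p_+]\,[Z,p_-]}{[p_+,p_-]}\,D_\psi(f)\,\rho\,d\sigma(\omega).
\end{equation}
Here $f$ and $\rho$ are evaluated at $y-R\omega$, and $D_\psi(s)$ is $(t_+-t_-)^2$ times the third divided difference of the function $\tau\mapsto(s-\tau)\psi(\tau)$ at the nodes $t_-,t_-,t_+,t_+$.
\end{lemb}

\begin{proof}[Proof of Lemma~\ref{l1b}]
First take $\rho,f,\psi$ as in Lemma~\ref{l2b}. By the mean value theorem for divided differences,
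$$
D_\psi(s)=(t_+-t_-)^2\Bigl(\frac{(s-\xi)\,\psi'''(\xi)}6-\frac{\psi''(\xi)}2\Bigr)
$$
for some $\xi\in[t_-,t_+]\subset[0,1]$. In particular, $D_{\tau^2}(s)=-(t_+-t_-)^2$. In \eqref{identity}, the function $D_\psi$ is evaluated only at points of $[0,1]$. It is integrated against a measure that does not depend on $\psi$ and is nonnegative, because $Z,p_\pm\in\CC$. So $\Lambda\ge0$ and \eqref{dom} hold pointwise.

For general $\psi$ we use its Bernstein polynomials. They converge to $\psi$ uniformly on $[0,1]$, and their second and third derivatives are bounded there by $\|\psi''\|_\infty$ and $\|\psi'''\|_\infty$. For general $\mu$ and $f$, take compactly supported nonnegative mollifiers $\eta_k$ and put
$$
\rho_k=\mu*\eta_k+1/k,\qquad f_k=\bigl((f\mu)*\eta_k\bigr)/\rho_k .
$$
The corresponding fields are $P*\eta_k+e_0/k$ and $Q*\eta_k$, the convolution being in $y$. They converge to $P$ and $Q$ locally uniformly. Since $J_\psi$ is continuous and $|J_\psi|\le\sqrt2\,p_0\|\psi\|_\infty$, in both approximations the Bellman fields converge pointwise and locally boundedly. Hence the inequalities
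$$
\Lambda\ge0,\qquad\bigl(\tfrac12\|\psi''\|_\infty+\tfrac16\|\psi'''\|_\infty\bigr)\Lambda\pm\dv J_\psi(P,Q)\ge0
$$
persist in the sense of distributions. A nonnegative distribution is a measure, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l2b}]
We differentiate $J_\psi$, then $P$ and $Q$, and apply the chain rule.

Divide $\psi$ by the quadratic polynomial \eqref{N}:
\begin{equation}\label{division}
\psi(\tau)=c_0+c_1\tau+h(\tau)N(\tau).
\end{equation}
The numbers $c_0,c_1$ and the coefficients of $h$ are smooth functions of $(p,q)$, homogeneous of degree $0$. By \eqref{J}, $J_\psi=c_0p+c_1q$. So $J_\psi$ is smooth and homogeneous of degree $1$.

For $s\in\R$ and $X\in\R^{1+n}$, let a dot denote the derivative in the direction $(\dot p,\dot q)=(X,sX)$. Define the linear operator $L_s$ by
$$
L_sX=\dot J_\psi=(c_0+c_1s)X+\dot c_0\,p+\dot c_1\,q .
$$
Differentiate \eqref{division} with $\tau$ held fixed, and then take $\tau$ to be a root of $N$. This gives
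\begin{equation}\label{roots}
\dot c_0+\dot c_1\tau=-2h(\tau)(s-\tau)\,\frac{[q-\tau p,X]}{[p,p]},\qquad\tau=t_\pm .
\end{equation}
If $t_-=t_+=t$, then $q=tp$, the right side of \eqref{roots} is zero, and $L_s=(c_0+c_1s)\,\mathrm{Id}$.

Otherwise, put $\Delta=t_+-t_-$. We have $q-t_+p=-\Delta p_-$ and $q-t_-p=\Delta p_+$, while $\dot c_0p+\dot c_1q=\sum_\pm(\dot c_0+\dot c_1t_\pm)p_\pm$. With $k(\tau)=(s-\tau)h(\tau)$, formula \eqref{roots} gives
$$
L_sX=(c_0+c_1s)X+\frac{\Delta}{[p_+,p_-]}\Bigl(k(t_+)\,[p_-,X]\,p_+-k(t_-)\,[p_+,X]\,p_-\Bigr).
$$
By \eqref{division}, $(s-\tau)\psi(\tau)$ differs from $k(\tau)N(\tau)$ by a polynomial of degree at most $2$. So its third divided difference at $t_-,t_-,t_+,t_+$ equals $(k(t_+)-k(t_-))/\Delta$. That is, $D_\psi(s)=\Delta\,(k(t_+)-k(t_-))$. Using $[Z,Z]=0$, we find
\begin{equation}\label{L}
[Z,L_sZ]=\frac{[Z,p_+][Z,p_-]}{[p_+,p_-]}\,D_\psi(s),\qquad
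\tr L_s=(n+1)(c_0+c_1s)+D_\psi(s).
\end{equation}

Next, $P(R,y)$ is the average of $(1,u)\rho(y-Ru)$ over the unit ball $|u|<1$. On the function $\rho(y-Ru)$, the operators $R\partial_R$ and $R\partial_{y_j}$ act as $u\cdot\nabla_u$ and $-\partial_{u_j}$. Integration by parts in $u$ yields
\begin{align*}
R\,\partial_RP&=n\int Z\rho\,d\sigma+P_0e_0-(n+1)P,\\
R\,\partial_{y_j}P&=-n\int\omega_jZ\rho\,d\sigma+P_0e_j .
\end{align*}
The same formulas hold for $Q$, with $f\rho$ in place of $\rho$. Put $\theta=Q_0/P_0$. By the chain rule and Euler's identity for homogeneous functions,
$$
R\,\dv J_\psi(P,Q)=n\int[Z,L_fZ]\,\rho\,d\sigma+P_0\tr L_\theta-(n+1)(J_\psi)_0 .
$$
Finally, $(J_\psi)_0=P_0(c_0+c_1\theta)$. If $t_-<t_+$, substituting \eqref{L} gives \eqref{identity}. If $t_-=t_+$, then $L_s=(c_0+c_1s)\,\mathrm{Id}$ and the right side is zero.
\end{proof}

\subsection{How to find the Bellman field}
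The following remarks explain the choice \eqref{J}; the proofs do not depend on them.

The fields $P$ and $Q$ are divergence-free. One looks for a homogeneous function of the two whose flux through the planes $R=\mathrm{const}$ decreases from $\int f^2d\mu$, as the second moment of a reversed martingale would. When a ball moves, it gains or loses mass at boundary points $y-R\omega$. This changes $(P,Q)$ in the direction $(Z,fZ)$, and the contribution to the divergence is $[Z,L_fZ]$. Nothing is known about $\mu$ or $f$ on the boundary sphere, so this expression must have a sign for \emph{every} $\omega$ and \emph{every} value of $f$.

Because $[Z,Z]=0$, it is enough that $f^2Z-L_fZ\in\CC$. That is a convexity condition with respect to the order defined by $\CC$, and it suggests imitating the jointly convex matrix function $qp^{-1}q$, familiar from the theory of operator means \cite{ka}. Its Lorentzian counterpart is
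$$
J_{\tau^2}(p,q)=\frac{2[p,q]\,q-[q,q]\,p}{[p,p]} .
$$
The numerator has the form of the energy--momentum tensor of the wave equation, applied to $p$.

This field alone cannot be split as in Step~2, since it does not vanish on the balls dominated by $G$. For that one needs a function $\psi$ vanishing on an interval. Formula \eqref{identity} shows that the price of using one is an absolute constant.

\section{The case of simplices}

Here an exact splitting is available, provided the pieces are allowed to overlap. Let $\lambda_0,\dots,\lambda_n$ be the barycentric coordinates of $S$. For $0\le t<1$, the set $S_{i,t}=S\cap\{\lambda_i>t\}$ is a homothetic copy of $S$ with ratio $1-t$, and
\begin{equation}\label{split}
1_S=\sum_{i=0}^n\lambda_i1_S=\sum_{i=0}^n\int_0^11_{S_{i,t}}\,dt .
\end{equation}
We divide the proof of Theorem~\ref{t2s} into the estimate and its sharpness.

\begin{lems}\label{l1s}
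Inequality \eqref{sharp} holds.
\end{lems}

\begin{proof}
Fix $\delta\in(\ve,1)$. For a measure $\nu$, let $M(\nu)=\int(1,\varphi,\varphi^2)\,d\nu=(M_0,M_1,M_2)$, and put
$$
\Phi(M)=M_0\,\mathbf B_\delta(M_1/M_0,M_2/M_0),\qquad\Phi(0)=0 .
$$
We abbreviate $\Phi(M(\nu))$ to $\Phi(\nu)$. The tilts of one simplex form a convex set, and all their averages lie in $\Omega_\ve$, where $\mathbf B_\delta$ is smooth and locally concave. So if $\nu,\nu'$ are positive multiples of tilts of the same simplex, then
\begin{equation}\label{super}
\Phi(\nu+\nu')\ge\Phi(\nu)+\Phi(\nu'),\qquad\nabla\Phi(M(\nu))\cdot M(\nu')\ge\Phi(\nu').
\end{equation}
The second inequality follows from the first, applied to $\nu$ and $s\nu'$ as $s\to0$.

Fix $S$ and $i$, and let $\nu_t=(\lambda_i-t)_+\,\mu|_S$. The function $M(\nu_t)$ is Lipschitz in $t$, with derivative $-M(\mu|_{S_{i,t}})$ almost everywhere. As long as $\mu(S_{i,t})>0$, both $\nu_t$ and $\mu|_{S_{i,t}}$ are positive multiples of tilts of $S_{i,t}$. By \eqref{super}, $-\frac d{dt}\Phi(\nu_t)\ge\Phi(\mu|_{S_{i,t}})$ for almost all such $t$. We integrate, use $\Phi\ge0$, and sum over $i$ with the help of \eqref{super}:
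\begin{equation}\label{step}
\Phi(\mu|_S)\ge\sum_{i=0}^n\Phi(\lambda_i\mu|_S)\ge\sum_{i=0}^n\int_0^1\Phi(\mu|_{S_{i,t}})\,dt .
\end{equation}

We now iterate. Let $\xi$ be a random point with law $\mu$. Given $\xi$ and the simplex $S=S_k\ni\xi$, choose $(i,t)$ with density $1_{\{0<t<\lambda_i(\xi)\}}$ and set $S_{k+1}=S_{i,t}$. This is a probability density by \eqref{split}. By induction, the conditional law of $\xi$ given $S_0,\dots,S_k$ is $\mu_{S_k}$, and the conditional density of $(i,t)$ is $\mu(S_{i,t})/\mu(S)$. Thus \eqref{step} and \eqref{Bbounds} give
$$
\mathbf B_\delta\bigl(\av{\varphi}{S_0},\av{\varphi^2}{S_0}\bigr)\ge\E\,\mathbf B_\delta\bigl(\av{\varphi}{S_k},\av{\varphi^2}{S_k}\bigr)\ge\E\,e^{\av{\varphi}{S_k}} .
$$
Given $\xi$ and $S_k$, the mean of $t$ is $\frac12\sum\lambda_i(\xi)^2\ge\frac1{2(n+1)}$. Hence $\E\diam S_k\to0$. It follows that $\av{\varphi}{S_k}=\E(\varphi(\xi)\mid S_k)$ tends to $\varphi(\xi)$ in $L^1$: this is clear for uniformly continuous $\varphi$, and such functions are dense in $L^1(\mu)$. We apply Fatou's lemma along a subsequence and let $\delta\to\ve$. This proves the first inequality in \eqref{sharp}. The second is \eqref{Bbounds}.
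\end{proof}

\begin{lems}\label{l2s}
Let $\mu$ be normalized Lebesgue measure on $S_0$ and $0<\ve<1$. Then
$$
\sup\bigl\{\av{e^{\varphi-\av{\varphi}{S_0}}}{S_0}\colon\|\varphi\|_{ts}\le\ve\bigr\}\ge\frac{e^{-\ve}}{1-\ve}.
$$
\end{lems}

\begin{proof}
We realize a nearly extremal martingale by rapid oscillations. A device of this kind is used for $\BMO$ on the circle in \cite{stz}.

For a bounded map $X=(X_1,X_2)\colon\overline{S_0}\to\R^2$, let $\mathcal N(X)$ be the supremum of $\av{X_2}{\nu}-\av{X_1}{\nu}^2$ over all tilts of all simplices $S$. Suppose that $X$ and $Y$ are continuous, and that $X+sY$ takes values in $\Omega_\delta$ for all $s$ in a compact interval $I$. Let $h\colon\R\to I$ be measurable and $1$-periodic, with mean zero. Put $X^{(k)}(z)=X(z)+h(kz_1)Y(z)$. We claim that
\begin{equation}\label{osc}
\limsup_{k\to\infty}\mathcal N(X^{(k)})\le\max\{\mathcal N(X),\delta^2\}.
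\end{equation}
If $\diam S\le d$ and $z\in S$, then every tilted average of $X^{(k)}$ over $S$ is close to the segment $X(z)+IY(z)\subset\Omega_\delta$. The error tends to $0$ with $d$, uniformly in $k$. If $\diam S\ge d$, the densities of the tilts range over a relatively compact subset of $L^1$. So the averages of $h(kz_1)Y$ tend to zero uniformly as $k\to\infty$. This proves \eqref{osc}.

Fix $0<\ve_1<\delta<\ve$. Take $\eta>0$ with $\ve_1^2+\eta^2/4\le\delta^2$, and define $c>0$ by $c(c+\eta)=\ve_1^2$. Let
$$
T_u=(u,u^2+\ve_1^2),\qquad Y_u=(1,2u+\eta).
$$
At the point $T_u+sY_u$, the quantity $x_2-x_1^2$ equals $\ve_1^2+s\eta-s^2$. So for $s\in I=[-c,\eta]$ this point stays in $\Omega_\delta$. It moves from the point $(u-c,(u-c)^2)$ of the lower boundary to $T_{u+\eta}$.

Start with $X\equiv T_0$. Suppose that a continuous map $X$ with values in $\Omega_\delta$ and $\mathcal N(X)<\ve^2$ equals $T_u$ on an open set $O$. Take $Y=\chi Y_u$, where $\chi\in C_c(O)$, $0\le\chi\le1$, and $\chi=1$ on an open subset of nearly full measure in $O$. Take a continuous $h$ with values in $I$ and mean zero that equals $-c$ and $\eta$ on intervals of lengths nearly $\frac\eta{c+\eta}$ and $\frac c{c+\eta}$, respectively. For large $k$, the map $X^{(k)}$ is continuous, takes values in $\Omega_\delta$, and satisfies $\mathcal N(X^{(k)})<\ve^2$ by \eqref{osc}. It equals $(u-c,(u-c)^2)$ and $T_{u+\eta}$ on open subsets of $O$, in nearly the proportions just stated.

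Perform this step $m$ times. Then apply \eqref{osc} once more, with
$$
Y=\sqrt{X_2-X_1^2}\;(1,2X_1),\qquad I=[-1,1],\qquad h=\pm1 .
$$
The segments $X+IY$ are chords of the lower boundary that lie in $\Omega_\delta$. So the resulting map has the form $(\varphi,\varphi^2)$, with $\|\varphi\|_{ts}<\ve$. Values that were already on the lower boundary have not changed.

For fixed $m$, all errors can be made as small as we wish, and so can $|\av{\varphi}{S_0}|$. Hence the supremum in the lemma is at least
$$
\sum_{j=0}^{m-1}\frac\eta{c+\eta}\Bigl(\frac c{c+\eta}\Bigr)^je^{j\eta-c}.
$$
For small $\eta$, this tends to $\eta e^{-c}/(c+\eta-ce^\eta)$ as $m\to\infty$. As $\eta\to0$ we have $c\to\ve_1$, and the last expression tends to $e^{-\ve_1}/(1-\ve_1)$. It remains to let $\ve_1\to\ve$.
\end{proof}

The supremum in Lemma~\ref{l2s} is nondecreasing in $\ve$, so it is infinite for $\ve\ge1$. This completes the proof of Theorem~\ref{t2s}.

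\begin{proof}[Proof of Theorem~\ref{t1s}]
The inequality $\|\varphi\|_s\le\|\varphi\|_{ts}$ is clear. For the converse, suppose first that $\varphi$ is bounded and that $\kappa=\|\varphi\|_{ts}>0$. Fix $S$ and put $g=\varphi-\av{\varphi}{S}$. Theorem~\ref{t2s}, applied on $S$ to $\pm g/(2\kappa)$, gives
\begin{equation}\label{exp}
\av{e^{|g|/(2\kappa)}}{S}\le4e^{-1/2}<3 .
\end{equation}
So $\av{|g|^7}{S}\le C_1\kappa^7$ with an absolute constant $C_1$. By Proposition~\ref{pr1} and the Cauchy--Schwarz inequality, every tilt $\nu$ of $S$ satisfies
$$
\av{g^2}{\nu}^4\le4\av{g^4}{S}^2\le4\av{|g|}{S}\av{|g|^7}{S}\le4C_1\|\varphi\|_s\,\kappa^7 .
$$
The variance of $\varphi$ under $\nu$ is at most $\av{g^2}{\nu}$. Taking the supremum over $S$ and $\nu$, we get $\kappa^8\le4C_1\|\varphi\|_s\kappa^7$, that is, $\kappa\le4C_1\|\varphi\|_s$.

Truncating a general $\varphi$ at the levels $\pm k$ at most doubles $\|\varphi\|_s$. Fatou's lemma then gives $\|\varphi\|_{ts}\le8C_1\|\varphi\|_s$. The last assertion of the theorem follows as in \eqref{exp}.
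\end{proof}

\section{Conclusion}

We have given two substitutes for the one-dimensional splitting lemma. For simplices, the overlapping splitting \eqref{split} preserves the exact constant. For balls, the identity \eqref{identity} loses only an absolute factor. Neither requires doubling, and neither loses anything as the dimension grows. Three questions remain open here.

\medskip
1. Are the affine weights needed in Theorem~\ref{t2b}?

\medskip
Our argument removes them whenever $\av{\ell^2}{B}\le K\av{\ell}{B}^2$ for all balls $B$ and all affine $\ell$ positive on $B$. The rate is then $1/(340K)$, and Theorem~\ref{t1b} is the case $K=2$. We do not know whether Theorem~\ref{t1b} holds, with some absolute constant, for all probability measures that vanish on spheres.

\medskip
2. What is the best rate for balls?

\medskip
We have not tried to optimize the numbers $85$ and $680$. An exact result would call for a sign in \eqref{identity} for all convex $\psi$. The term $(s-\xi)\psi'''(\xi)$ in $D_\psi$ prevents this.

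\medskip
3. Can the ball be replaced by any convex body in Theorem~\ref{t1b}?

\medskip
The fields \eqref{PQ} can be defined for the homothetic copies of any convex body, and they are always divergence-free. The ball and the simplex are special in that the cones over them are symmetric, and so have a functional calculus. For the cube and a general log-concave measure, another idea seems to be needed.

\begin{thebibliography}{99}

\bibitem{css} M.~Cwikel, Y.~Sagher, P.~Shvartsman, A new look at the John--Nirenberg and John--Str\"omberg theorems for BMO, \emph{J. Funct. Anal.} 263 (2012), 129--166.

\bibitem{fk} J.~Faraut, A.~Kor\'anyi, \emph{Analysis on Symmetric Cones}, Oxford University Press, 1994.

\bibitem{jn} F.~John, L.~Nirenberg, On functions of bounded mean oscillation, \emph{Comm. Pure Appl. Math.} 14 (1961), 415--426.

\bibitem{kor} A.~A.~Korenovskii, Riesz rising sun lemma for several variables and the John--Nirenberg inequality, \emph{Math. Notes} 77 (2005), 48--60.

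\bibitem{ka} F.~Kubo, T.~Ando, Means of positive linear operators, \emph{Math. Ann.} 246 (1980), 205--224.

\bibitem{mmno} J.~Mateu, P.~Mattila, A.~Nicolau, J.~Orobitg, BMO for nondoubling measures, \emph{Duke Math. J.} 102 (2000), 533--565.

\bibitem{pr} A.~Pr\'ekopa, Logarithmic concave measures with application to stochastic programming, \emph{Acta Sci. Math. (Szeged)} 32 (1971), 301--316.

\bibitem{sv} L.~Slavin, V.~Vasyunin, Sharp results in the integral-form John--Nirenberg inequality, \emph{Trans. Amer. Math. Soc.} 363 (2011), 4135--4169; arXiv:0709.4332.

\bibitem{sv2} L.~Slavin, V.~Vasyunin, Inequalities for BMO on $\alpha$-trees, \emph{Int. Math. Res. Not.} 2016, no.~13, 4078--4102.

\bibitem{sz} L.~Slavin, P.~Zatitskii, Dimension-free estimates for semigroup BMO and $A_p$, \emph{Indiana Univ. Math. J.} 70 (2021), 2677--2692.

\bibitem{stz} D.~Stolyarov, P.~Zatitskiy, Sharp transference principle for BMO and $A_p$, arXiv:1908.09497.

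\bibitem{wik} I.~Wik, On John and Nirenberg's theorem, \emph{Ark. Mat.} 28 (1990), 193--199.

\bibitem{xie} X.~Xie, The John--Nirenberg inequality is dimension-free, arXiv:2612.49131.

\end{thebibliography}

\end{document}
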